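# Sharp Khinchin inequalities for all real exponents $2\le q\le p$ and all Lee–Yang distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in Khinchin's inequality $\|S\|_p\le C_{p,q}\|S\|_q$ is the Gaussian one for all real $2\le q\le p$. This was known when $q=2$, when $q=4$, and when both exponents are even. Our proof covers every random variable of Newman's type $\mathscr L$, including magnetisations of ferromagnets. We also extend Szarek's inequality $\|X\|_2\le\sqrt2\,\|X\|_1$ to this whole class.

## 1. Introduction

Let $G$ be a standard Gaussian variable and $\gamma_p=\|G\|_p$. For $0<q\le p$, let $C_{p,q}$ be the least constant such that $\|S\|_p\le C_{p,q}\|S\|_q$ for all sums $S=\sum a_j\varepsilon_j$ of independent random signs. The central limit theorem gives $C_{p,q}\ge\gamma_p/\gamma_q$. For $q\ge2$, equality was known in three cases:

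- $q=2$, by Haagerup [H], after work of Whittle and Young for $p\ge3$;
- $p$ and $q$ both even, by Nayar and Oleszkiewicz [NO], after work of Czerwiński;
- $q=4$, by Barański, Murawski, Nayar and Oleszkiewicz [BMNO], with finite-dimensional refinements by Gao and Qian [GQ].

Following Newman [N1], a symmetric random variable $X$ is of **type $\mathscr L$** if $|\mathbb Ee^{zX}|\le Ce^{C'|z|^2}$ on $\mathbb C$ and all zeros of $\mathbb Ee^{zX}$ are purely imaginary. This class is closed under independent sums. It contains all Rademacher sums and, by the Lee–Yang theorem, magnetisations of ferromagnets in zero field.

For this class, Newman [N2] proved the Gaussian bound for $q=2$ and even $p$. Havrilla, Nayar and Tkocz [HNT] proved it for all even $p,q$, and for $q=2$, $p\ge3$ on a subclass. Chávez and Sheng [CS] gave stability estimates for even moments. We remove the restrictions on the exponents.

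**Theorem 1.** *If $X$ is a nonzero random variable of type $\mathscr L$, then for all real $2\le q<p$,*
$$\|X\|_p\le\frac{\gamma_p}{\gamma_q}\,\|X\|_q ,$$
*with equality if and only if $X$ is Gaussian.*

**Corollary 2.** *$C_{p,q}=\gamma_p/\gamma_q$ for all real $2\le q\le p$.*

Szarek's theorem $C_{2,1}=\sqrt2$ [Sz] also follows from the location of the zeros alone.

**Theorem 3.** *If $X$ is of type $\mathscr L$, then $\|X\|_2\le\sqrt2\,\|X\|_1$. More generally, $\|X\|_p\le2^{1/q-1/p}\|X\|_q$ whenever $0<q\le1$ and $q\le p\le2$. Equality holds for $X=\varepsilon_1+\varepsilon_2$.*

**Corollary 4.** *The inequalities of Theorems 1 and 3 also hold for the following random variables.*

*(a) $\sum a_j\sigma_j$, where $\sigma\in\{-1,1\}^n$ has law proportional to $\exp(\sum h_j\sigma_j+\sum J_{jk}\sigma_j\sigma_k)$ and $a_j,h_j,J_{jk}\ge0$.*

*(b) $\|\sum X_jv_j\|$, where the $X_j$ are independent of type $\mathscr L$ and the $v_j$ lie in a Hilbert space.*

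*Moreover, let $V=\sum a_j\xi_j$, with the $\xi_j$ independent and uniform on $S^{d-1}$, and let $Z$ be standard Gaussian in $\mathbb R^d$. Then $(\mathbb E|V|^p/\mathbb E|Z|^p)^{1/p}$ is nonincreasing for $p\ge2$. The case $d=2$ covers Steinhaus sums.*

We do not determine $C_{p,q}$ for all $q<2$. In that range neither of the two classical extremisers need be optimal. For $(p,q)=(9/2,1)$, the sum of four signs has norm ratio $1.741\ldots$, while $\gamma_p/\gamma_q=1.734\ldots$ and $2^{1/q-1/p}=1.714\ldots$

**Method.** The zero-bias transform of Goldstein and Reinert [GR] preserves type $\mathscr L$ and shifts exponents by $2$. Related identities for Rademacher sums are used in [BMNO, TT]. This reduces Theorem 1 to exponents in $[2,4]$. There we use a Fourier representation of moments, as Haagerup did. The Hadamard product, the tool of [N2, HNT], controls the characteristic function on an interval determined by the fourth moment. Positive definiteness controls the rest. All decimal estimates below are evaluations of displayed formulas and can be checked with a calculator.

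## 2. Reductions

Let $X$ be of type $\mathscr L$ with $\mathbb EX^2=1$. By Hadamard's theorem [N1, Proposition 2],
$$\mathbb Ee^{zX}=e^{bz^2/2}\prod_j(1+\alpha_jz^2/2),$$
where $b\ge0$, $\alpha_1\ge\alpha_2\ge\dots\ge0$ and $b+\sum\alpha_j=1$. For $u\ge0$ put
$$F(u)=\mathbb E\cos(\sqrt{2u}\,X)=e^{-u}\prod_j(1-\alpha_ju)e^{\alpha_ju}.\tag{1}$$
Then $|F|\le1$. Set
$$\rho(s)=\frac{\mathbb E|X|^{2s}}{\mathbb E|G|^{2s}},\qquad \kappa_m=\sum_j\alpha_j^m,\qquad\kappa=\kappa_2 .$$
Since $F(u)=\sum_m\rho(m)(-u)^m/m!$, expanding (1) gives
$$\rho(2)=1-\kappa,\quad\rho(3)=1-3\kappa+2\kappa_3,\quad\rho(4)=1-6\kappa+3\kappa^2+8\kappa_3-6\kappa_4.\tag{2}$$
The variable $X$ is Gaussian exactly when $\kappa=0$. Until Section 6 we assume $\kappa>0$.

**Proposition 5.** *For $1\le s<2$ we have $s\rho'(s)<\rho(s)\log\rho(s)$.*

### Proposition 5 implies Theorem 1

Let $N_X(s)=s^{-1}\log\rho(s)$. We must show that $N_X$ strictly decreases on $[1,\infty)$. Rescaling $X$ only adds a constant to $N_X$. Proposition 5 gives the claim on $[1,2]$.

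Let $\widetilde X$ have law $x^2\,\mathbb P(X\in dx)$, and let $X^*$ be its product with an independent uniform variable on $[-1,1]$. If $m(z)=\mathbb Ee^{zX}$, then $\mathbb Ee^{zX^*}=m'(z)/z$. The product formula gives $\operatorname{Re}(m'/m)>0$ for $\operatorname{Re}z>0$. By evenness and Cauchy's estimates, $X^*$ is of type $\mathscr L$.

Since $\mathbb E|X^*|^p=\mathbb E|X|^{p+2}/(p+1)$, we have
$$N_X(s+1)=\frac{s}{s+1}N_{X^*}(s),\qquad N_{X^*}(1)=\log(1-\kappa)<0 .$$
If $N_{X^*}$ is nonincreasing on $[1,l]$, it is negative there, so $N_X$ strictly decreases on $[2,l+1]$. Induction on $l\ge2$, over the whole class, proves Theorem 1. ∎

### Proposition 5 when $\kappa\ge1/2$

Put $Y=X^2$, $L(s)=\log\mathbb EY^s$ and $H=sL'-L$. Let $H_G$ be the same function for $G$. The claim is equivalent to $H(s)<H_G(s)$.

Write $\psi=\Gamma'/\Gamma$. Then
$$H_G(1)=\log2+\psi(3/2)=0.7296\ldots$$
The bound $\psi'(x)\ge x^{-1}+x^{-2}/2$ gives $H_G'(s)=s\psi'(s+\frac12)\ge\frac89$ for $s\ge1$. Hence
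$$H_G(s)>0.729+\tfrac89(s-1).\tag{3}$$

On $[1,\infty)$, $L$ is convex and nonnegative, so
$$H(s)\le\frac{sL(2)}{2-s}\le\frac{s}{2-s}\log\frac32 .$$
The last function is convex. It is below $0.41$ at $s=1$ and below $0.95$ at $s=7/5$. With (3), this settles $1\le s\le7/5$.

For $7/5\le s\le2$, put $a=\sqrt\kappa$. The function $H$ is nondecreasing and $\kappa_3\le a^3$, so (2) gives
$$H(s)\le H(2)\le2L(3)-3L(2)\le\log\frac{25(1-a)(1+2a)^2}{3(1+a)^3}.$$
The right side decreases for $a\ge1/\sqrt2$ and is below $1.06$ at $a=1/\sqrt2$. By (3), $H_G(s)>1.08$. ∎

### An integral criterion

For the rest of the proof of Proposition 5, assume $\kappa\le1/2$ and put
$$T=\frac2\kappa\ge4,\qquad k(u)=T\,\frac{e^{-u}-F(u)}{u^2}.$$
The function $k$ is bounded, and is $O(u^{-2})$ at infinity.

For $1<s<2$, scaling shows that $\int_0^\infty(\cos(\sqrt{2u}\,x)-1+ux^2)u^{-s-1}du$ is a positive multiple of $|x|^{2s}$. Its expectation at $x=G$ is $\Gamma(-s)$. Writing $s=1+\eta$, we obtain
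$$T\,\frac{1-\rho(s)}s=\frac{\eta}{\Gamma(1-\eta)}\int_0^\infty k(u)u^{-\eta}\,du .$$
The derivative of this expression, for $0\le\eta<1$, is
$$D(\eta)=\int_0^\infty k(u)\,\omega_\eta(u)\,du,\qquad\omega_\eta(u)=\frac{\partial}{\partial\eta}\,\frac{\eta u^{-\eta}}{\Gamma(1-\eta)} .$$
If $D(\eta)>0$, then $s\rho'<\rho-1\le\rho\log\rho$. **It therefore suffices to prove $D(\eta)>0$ for $0\le\eta<1$.**

## 3. Pointwise bounds

Let $n=T/2=1/\kappa$, which need not be an integer. Define
$$F_0(u)=(1-u/n)_+^n,\qquad g(x)=|1-x|e^{x-x^2/2},$$
$$R(u)=\mathbf 1_{\{u>\sqrt T\}}\,e^{-u+u^2/T}\,g\big(\min\{u/\sqrt T,2\}\big)^2,$$
$$\Phi(x)=\frac{2\big(1-(1-x)e^x\big)}{x^2}=\sum_{m\ge0}\frac2{m+2}\,\frac{x^m}{m!}.$$
Since $g(1+y)=|y|e^{(1-y^2)/2}$, we have $g\le g(2)=1$. Also, $g$ increases on $[1,2]$ and is log-concave on $(1,\infty)$.

**Lemma 6.**

*(a) $|F(u)|\le e^{-u+u^2/T}$ for $u\ge0$. The right side is at most $(u/T)^2$ on $[\sqrt{2T},T]$.*

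*(b) $F\le F_0+R$ on $[0,\infty)$, and $R(u)\le(u/T)^2$ on $[0,T]$.*

*(c) $k(u)\le e^{-u}\Phi(\sqrt\kappa\,u)$ for $0<u\le\sqrt{2T}$.*

*Proof.* Put $x_j=\alpha_ju$, so that $\sum x_j^2=2u^2/T$. By (1),
$$|F(u)|=e^{-u+u^2/T}\prod_jg(x_j).\tag{4}$$

(a) The first claim follows from (4). The function $(T/u)^2e^{-u+u^2/T}$ is log-convex. It equals $1$ at $u=T$. At $u=\sqrt{2T}$ it equals $(re^{1-r})^2\le1$, where $r=\sqrt{T/2}$.

(b) Jensen's inequality for the probability measure $b\delta_0+\sum\alpha_j\delta_{\alpha_j}$ gives $\kappa_m\ge\kappa^{m-1}$. If $x_1<1$, then $\kappa u<1$ and
$$\log F(u)=-u-\sum_{m\ge2}\frac{\kappa_mu^m}m\le\log F_0(u).$$
If $x_2\le1\le x_1$, then $F(u)\le0$. If $x_2>1$, then $\bar x=(x_1+x_2)/2$ lies in $(1,u/\sqrt T]$ and $g(x_1)g(x_2)\le g(\bar x)^2$. In this case (4) gives $F(u)\le R(u)$.

For $u=z\sqrt T$ with $1\le z\le2$,
$$(T/u)^2R(u)=T(1-1/z)^2e^{-(\sqrt T-2)z}\le\tfrac T4e^{2-\sqrt T}\le1 .$$
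For $2\sqrt T\le u\le T$, use (a).

(c) Put $x=\sqrt\kappa\,u=(\sum x_j^2)^{1/2}\le2$. We must show
$$\prod_j(1-x_j)e^{x_j}\ge(1-x)e^x .$$
For $x<1$, expand the logarithms and use $\sum x_j^m\le x^m$ for $m\ge2$.

For $x\ge1$, we may assume that the product is negative. Then $x_1>1$, and either $x_2\le1$ or $x_3>1$. In the latter case $2x_2^2+1\le4$. So in both cases $x_2<5/4$. Since $|1-y|e^y\le1$ on $[0,5/4]$, the product has modulus at most $(x_1-1)e^{x_1}\le(x-1)e^x$. ∎

Let $k_0(u)=T(e^{-u}-F_0(u))/u^2$. By Lemma 6(b),
$$k(u)\ge k_0(u)-T^{-1}\mathbf 1_{\{u>\sqrt T\}}\qquad(0<u\le T).\tag{5}$$

**Lemma 7.** *We have $k_0(u)\ge e^{-u}$ on $(0,1]$. Moreover,*
$$\int_0^\infty k_0\ge1+\frac1{6n}-\frac1{60n^3}>1,\qquad\int_0^v\big(k_0(u)-e^{-u}\big)\,du\ge0\quad(v>0).$$

*Proof.* Integration by parts and the beta integral give
$$\frac1T\int_0^\infty k_0=\int_0^\infty\frac{(1-u/n)_+^{n-1}-e^{-u}}u\,du=\lim_{\epsilon\downarrow0}\Gamma(\epsilon)\Big(\frac{n^\epsilon\,\Gamma(n)}{\Gamma(n+\epsilon)}-1\Big)=\log n-\psi(n).$$
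The first integral bound is now the standard estimate $\log n-\psi(n)\ge\frac1{2n}+\frac1{12n^2}-\frac1{120n^4}$.

The difference $k_0(u)-e^{-u}$ has the sign of $1-u^2/(2n)-e^uF_0(u)$. This function vanishes at $0$ and has derivative
$$\frac un\Big(e^u(1-u/n)_+^{n-1}-1\Big).$$
The function $e^u(1-u/n)_+^{n-1}$ is log-concave, starts at $1$, increases on $[0,1]$, and eventually vanishes. Thus $k_0-e^{-u}$ is positive on $(0,1]$ and changes sign exactly once. Its total integral is positive, so all its partial integrals are nonnegative. ∎

## 4. The endpoint: $D(0)>0$

Since $\omega_0=1$,
$$D(0)=\int_0^\infty k=-T\rho'(1)=T\big(H_G(1)-\mathbb E[Y\log Y]\big).$$

### The case $\kappa\ge1/5$

If $\kappa\ge1/3$, Jensen's inequality gives $\mathbb E[Y\log Y]\le\log\mathbb EY^2\le\log2<H_G(1)$.

Suppose $1/5\le\kappa\le1/3$. The fourth derivative of $\log$ is negative. Hermite interpolation with double nodes at $1$ and $3$ therefore gives, for all $z>0$,
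$$\log z\le z-1+c(z-1)^2+c'(z-1)^2(z-3),\qquad c=\frac{\log3-2}4,\quad c'=\frac{4-3\log3}{12}.$$
Take $z=2Y/3$, multiply by $Y$ and use (2):
$$\begin{aligned}\mathbb E[Y\log Y]&\le\log\tfrac32+1-2\kappa+c\big(\tfrac{11}3-16\kappa+\tfrac{40}3\kappa_3\big)\\&\qquad+c'\big(\tfrac{79}9-\tfrac{302}3\kappa+\tfrac{280}3\kappa^2+\tfrac{1640}9\kappa_3-\tfrac{560}3\kappa_4\big)\\&\le1.095-4.30\kappa+5.48\kappa^2+7.69\kappa_3-10.95\kappa_4 .\end{aligned}$$
Since $7.69\alpha-10.95\alpha^2\le1.36$ for every $\alpha$, the last two terms sum to at most $1.36\kappa$. The resulting bound $1.095-2.94\kappa+5.48\kappa^2$ is convex. It is below $0.727<H_G(1)$ at both $\kappa=1/5$ and $\kappa=1/3$.

### The case $\kappa\le1/5$

Now $T\ge10$. We use positive definiteness to improve on $F\le1$ in an averaged sense. Let $\Lambda(y)=(1-\frac34|y|)_+$ and
$$w(y)=\Lambda(y)-\tfrac12\Lambda(y-\tfrac43)-\tfrac12\Lambda(y+\tfrac43).$$
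The Fourier transform of $w$ is $\widehat\Lambda(\xi)(1-\cos\frac43\xi)\ge0$. With $\beta(v)=w(\sqrt v)/(2\sqrt v)$, it follows that
$$\int_0^\infty F(Tv)\beta(v)\,dv=\mathbb E\int_0^\infty\cos(\sqrt{2T}\,yX)\,w(y)\,dy\ge0.\tag{6}$$

Explicitly, $w(y)=1-\frac98y$ on $[0,\frac43]$, $w(y)=\frac38y-1$ on $[\frac43,\frac83]$, and $w=0$ beyond. For $y\ge0$, the function $y^3w(y)/2$ has maximum $1/27$, at $y=2/3$, and minimum $-1$, at $y=2$. Also $\int_1^\infty w=-7/16$. Hence
$$0\le v^{-2}+\beta(v)\le\tfrac{28}{27}v^{-2},\qquad\int_1^\infty(v^{-2}+\beta(v))\,dv=\tfrac9{16}.$$

Substituting $u=Tv$ in $D(0)$ and subtracting (6), we obtain
$$D(0)\ge\int_0^\infty k_0-\int_0^\infty F_0(Tv)\beta(v)\,dv-\int_0^\infty(F-F_0)(Tv)\,(v^{-2}+\beta(v))\,dv .$$
Since $n\ge5$, the middle integral is at most
$$\int_0^{1/\sqrt2}(1-2y^2)^5\big(1-\tfrac98y\big)\,dy=\frac{256}{693\sqrt2}-\frac3{64}<0.215 .$$
In the last integral, use $F-F_0\le R$ for $v\le1$ and $F-F_0\le1$ for $v>1$. This gives
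$$D(0)\ge\int_0^\infty k_0-0.215-\tfrac9{16}-\tfrac{28}{27}\big(I+J(T)\big),\tag{7}$$
where
$$I=\int_0^{1/2}\frac{R(Tv)}{v^2}\,dv,\qquad J(T)=\int_{1/2}^1\frac{e^{-Tv(1-v)}}{v^2}\,dv .$$

*Bound for $I$.* Write $\sqrt T=2+2d$ and $v=(1+y)/\sqrt T$. Only $0\le y\le d$ contributes. In that range,
$$Tv(1-v)=1+2d+2dy-y^2\ge1+2d+y^2 .$$
Furthermore, $g(\min\{1+y,2\})^2\le y(1+y)^2/2$. This is clear for $y\ge1$. For $y\le1$ it follows from $g(1+y)^2\le ey^2/(1+y^2)$ and
$$(1+y)^2(1+y^2)=\tfrac{11}2y+(1-2y)^2(1+\tfrac y2)+y^4\ge2ey .$$
Finally, $\int_0^dye^{-y^2}dy=\frac12(1-e^{-d^2})\le\frac{d^2}{2+d^2}\le\frac d{2\sqrt2}$. Therefore
$$I\le(1+d)e^{-1-2d}\int_0^dye^{-y^2}dy\le\frac{d(1+d)e^{-1-2d}}{2\sqrt2}<0.04,$$
because the last fraction is largest at $d=1/\sqrt2$.

*Bound for $J$.* The integrand decreases in $T$ and is convex in $v$. So the trapezoidal rule gives an upper bound. The table lists values of the integrand, rounded up.

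| $v$ | 0.5 | 0.6 | 0.7 | 0.8 | 0.9 | 1 | bound on $J(T)$ |
|---|---|---|---|---|---|---|---|
| $T=10$ | 0.329 | 0.252 | 0.250 | 0.316 | 0.502 | 1 | 0.199 |
| $T=12$ | 0.200 | 0.156 | 0.165 | 0.230 | 0.420 | 1 | 0.158 |

For $10\le T\le12$, Lemma 7 and (7) give
$$D(0)\ge1.027-0.215-0.5625-\tfrac{28}{27}(0.239)>0 .$$
For $T\ge12$, they give
$$D(0)\ge1-0.215-0.5625-\tfrac{28}{27}(0.198)>0 .$$
This proves $D(0)>0$ in all cases. ∎

## 5. The range $0<\eta<1$

Fix $\eta$ and write $\omega=\omega_\eta$. Then
$$\omega(u)=\frac{\eta u^{-\eta}}{\Gamma(1-\eta)}\log\frac Uu,\qquad U=U(\eta)=\exp\Big(\frac1\eta+\psi(1-\eta)\Big).$$
Differentiating the corresponding gamma integrals in $\eta$ gives
$$\int_0^\infty e^{-u}\,\omega(u)\,du=1,\qquad\int_0^\infty\frac{1-e^{-u}}u\,\omega(u)\,du=0.\tag{8}$$
The function $\omega$ decreases until $u=Ue^{1/\eta}$. There it attains its minimum $-M$, where
$$M=M(\eta)=\frac{e^{-2-\eta\psi(1-\eta)}}{\Gamma(1-\eta)}.$$
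The function $U$ decreases in $\eta$. The function $M$ increases, since $(\log M)'=\eta\psi'(1-\eta)$. From $\psi(\frac12)=-1.9635\ldots$, $\psi(\frac13)=-3.1320\ldots$ and $\Gamma(\frac13)=2.6789\ldots$ we get
$$U(\tfrac12)<2,\qquad U(\tfrac23)<\tfrac15,\qquad M(\tfrac12)<0.21,\qquad M(\tfrac23)<0.41 .$$

### Case 1: $U>T$

Here $\omega(T)>0$. By Section 4,
$$D(\eta)\ge\int_0^\infty k(u)\big(\omega(u)-\omega(T)\big)\,du .$$
The function
$$\mu(u)=-u\omega'(u)=\frac{\eta u^{-\eta}}{\Gamma(1-\eta)}\Big(1+\eta\log\frac Uu\Big)$$
is positive and decreasing for $u<Ue^{1/\eta}$, and negative afterwards. Thus $\mu\ge\mu(T)>0$ on $(0,T]$, and
$$0\le\omega(T)-\omega(u)\le\mu(T)\log(u/T)\qquad(u\ge T).$$
For $u\ge T$ we have $k(u)\le(1+e^{-4})T/u^2$. So the integral over $[T,\infty)$ is at least $-1.02\,\mu(T)$.

For $v\le T$, (5) and Lemma 7 give
$$K(v):=\int_0^vk\ge1-e^{-v}-\frac{(v-\sqrt T)_+}T\ge0,$$
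where the last step uses $e^{-\sqrt T}\le1/\sqrt T$. Recall that $\int_0^T(1-e^{-v})\,dv/v$ exceeds $\log T$ by at least Euler's constant. Integrating by parts, the integral over $[0,T]$ equals
$$\int_0^TK(v)\mu(v)\frac{dv}v\ge\mu(T)\Big(\log T+0.577-1+\frac1{\sqrt T}\Big)>1.4\,\mu(T).$$
Hence $D(\eta)>0$.

### Case 2: $U\le T$ and $\eta\le2/3$

For $0\le x\le2$ we have $\Phi(x)\le1+\frac23x+\frac12x^2$. Indeed, by the power series it suffices to check $x=2$, and $\Phi(2)=(1+e^2)/2<13/3$. Lemma 6(a),(c) and $|F|\le1$ now give
$$k(u)-e^{-u}\le\begin{cases}e^{-u}\big(\frac23\sqrt\kappa\,u+\frac12\kappa u^2\big),&u\le\sqrt{2T},\\ 1/T,&\sqrt{2T}\le u\le T,\\ T/u^2,&u\ge T.\end{cases}$$
Consequently,
$$\int_0^\infty(k-e^{-u})_+\,du\le\big(\tfrac23\sqrt\kappa+\kappa\big)+(1-\sqrt\kappa)+1<2.3 .$$

By (8), $D(\eta)=1+\int_0^\infty(k-e^{-u})\,\omega\,du$. The integral over $[U,\infty)$ is at least $-2.3M$. On $(0,U]$ the weight $\omega$ is nonnegative and decreasing, so Lemma 7 gives $\int_0^U(k_0-e^{-u})\,\omega\,du\ge0$.

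If $U\le\sqrt T$, then (5) yields
$$D(\eta)\ge1-2.3\cdot0.41>0 .$$

If $\sqrt T<U\le T$, then $U>2$, so $\eta<1/2$ and $M<0.21$. The extra term in (5) costs at most
$$\omega(\sqrt T)\le\omega(\sqrt U)=\frac{ze^{-z}}{\Gamma(1-\eta)}\le\frac1e,\qquad z=\tfrac\eta2\log U .$$
Thus $D(\eta)\ge1-e^{-1}-2.3\cdot0.21>0$.

### Case 3: $\eta\ge2/3$

Put
$$\Delta(u)=\frac{1-e^{-u}}u-k(u),\qquad W(u)=u^{-\eta}\log\frac uU .$$
By (8), $D(\eta)$ is a positive multiple of $\int_0^\infty\Delta W$. We use three bounds on $\Delta$.

*(i) $\Delta(u)\le u/2$ for $u\le1$.* By (5) and Lemma 7, $k\ge e^{-u}$ there. Hence $\Delta(u)\le u^{-1}\int_0^uve^{-v}dv\le u/2$.

*(ii) $\Delta(u)\ge u/35$ for $u\le2\sqrt2$.* Lemma 6(c) and $\kappa\le1/2$ give
$$e^u\Big(\Delta(u)-\frac u{35}\Big)\ge\frac{e^u-1}u-\Phi\Big(\frac u{\sqrt2}\Big)-\frac{ue^u}{35}=\sum_{m\ge1}\Big(\frac1{m+1}-\frac{2^{1-m/2}}{m+2}-\frac m{35}\Big)\frac{u^m}{m!}.$$
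The coefficients are positive for $m\le4$ and negative for $m\ge5$. (For $m=1$ this is the inequality $\sqrt2<99/70$.) So the sum divided by $u^4$ is decreasing. At $u=2\sqrt2$ the sum equals $0.066\ldots>0$, which proves (ii).

*(iii) $\Delta(u)\ge-2e^{-u}/u$ for $u\ge2\sqrt2$.* This says that $e^uk(u)\le\chi(u)$, where $\chi(y)=(1+e^y)/y$ increases for $y\ge2$. There are three ranges.

- If $u\le\sqrt{2T}$, Lemma 6(c) gives $e^uk\le\Phi(2)=\chi(2)$.
- If $\sqrt{2T}\le u\le T$, Lemma 6(a) gives $e^uk\le\chi(u^2/T)$, and $2\le u^2/T\le u$.
- If $u\ge T$, then $|F|\le1$ gives $e^uk\le(T/u)\chi(u)$.

We have $U<1/5$ and $Ue^{1/\eta}<1$. Hence $W$ is positive and decreasing on $[1,\infty)$. By (ii) and (iii),
$$\int_2^\infty\Delta W\ge W(2\sqrt2)\Big(\frac2{35}-\frac{e^{-2\sqrt2}}{\sqrt2}\Big)>0 .$$
By (ii),
$$\int_U^2\Delta W\ge\frac1{35}\int_1^2\log(5u)\,du=\frac{\log20-1}{35}>0.057 .$$
By (i),
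$$-\int_0^U\Delta W\le\frac{U^{2-\eta}}{2(2-\eta)^2}\le\frac U{2(2-\eta)^2}\le\frac9{160}<0.057 .$$
For the bound $9/160$ we used that $U/(2-\eta)^2$ decreases in $\eta$: its logarithmic derivative is $-\eta^{-2}-\psi'(1-\eta)+2/(2-\eta)<0$. Adding the three estimates gives $D(\eta)>0$.

This completes the proofs of Proposition 5 and Theorem 1. ∎

## 6. Proof of Theorem 3

We use a continuous form of Hermite's criterion: the Bezoutian of a real-rooted function and its derivative is positive semidefinite. See [KN, Sa] for this classical circle of ideas.

Let $\phi(t)=\mathbb Ee^{itX}$, and let $\tau$ run over its zeros with multiplicity. These zeros are real. Logarithmic differentiation of the Hadamard product gives, for real $s,t$,
$$B(s,t):=\frac{\phi(s)\phi'(t)-\phi'(s)\phi(t)}{s-t}=b\,\phi(s)\phi(t)+\sum_\tau\frac{\phi(s)}{s-\tau}\cdot\frac{\phi(t)}{t-\tau},$$
with removable singularities filled in by continuity. Thus $B$ is a positive semidefinite kernel.

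Let $X'$ be an independent copy of $X$. For bounded Borel functions $f,h$, define
$$Q(f,h)=\mathbb E\Big[(X-X')\int_{X'}^Xf(z)\,\overline{h(z-X-X')}\,dz\Big].$$
Direct integration gives $Q(e^{is\,\cdot},e^{it\,\cdot})=2B(s,t)$. Hence $Q(f,f)\ge0$ for every trigonometric polynomial $f$ with real frequencies.

The sign function is a pointwise limit of uniformly bounded trigonometric polynomials: take suitable Fejér means of square waves of growing period. By dominated convergence, $Q(\operatorname{sgn},\operatorname{sgn})\ge0$.

Put $A=|X|$ and $A'=|X'|$. When $X$ and $X'$ have equal signs, the expression inside the expectation is $-(A-A')^2$. When they have opposite signs, it is $(A+A')^2-2|A^2-A'^2|$. The two formulas agree if $AA'=0$. By symmetry we may average them, which gives
$$2(\mathbb EA)^2\ge\mathbb E|A^2-A'^2|\ge\mathbb E(A-A')^2=2\,\mathbb EA^2-2(\mathbb EA)^2 .$$
This is $\|X\|_2\le\sqrt2\,\|X\|_1$.

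For nonzero $X$, the function $x\mapsto\log\|X\|_{1/x}$ is convex by Hölder's inequality. We have shown that its slope over $[\frac12,1]$ is at least $-\log2$. The same then holds over $[\frac1p,\frac1q]$ whenever $p\le2$ and $q\le1$, which is the general inequality. The equality case follows from $\|\varepsilon_1+\varepsilon_2\|_p=2^{1-1/p}$. ∎

## 7. Proofs of the corollaries

Rademacher sums are of type $\mathscr L$. Corollary 2 therefore follows from Theorem 1 and the central limit theorem.

For Corollary 4(a), let $\varepsilon$ be an independent random sign. By the Lee–Yang theorem with Griffiths' ghost spin, $\varepsilon\sum a_j\sigma_j$ is of type $\mathscr L$; see [HNT, proof of Corollary 4]. It has the same absolute moments as $\sum a_j\sigma_j$.

For (b) we follow the Orlicz–Szarek argument [Sz, Remark 3]. Using Gaussian variables, embed the real span of the $v_j$ isometrically in $L_q(\Omega')$. For each $t\in\Omega'$, the variable $S(t)=\sum X_jv_j(t)$ is of type $\mathscr L$. Let $C$ be the scalar constant. Minkowski's inequality and Fubini's theorem give
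$$\big\|\,\|S\|_{L_q(\Omega')}\big\|_p\le\big\|\,\|S\|_p\big\|_{L_q(\Omega')}\le C\,\big\|\,\|S\|_q\big\|_{L_q(\Omega')}=C\,\big\|\,\|S\|_{L_q(\Omega')}\big\|_q .$$

Finally, the first coordinate of $\xi_j$ has characteristic function proportional to $t^{1-d/2}J_{d/2-1}(t)$, and this Bessel function has only real zeros. So the first coordinate $V_1$ of $V$ is of type $\mathscr L$. Rotational invariance gives $\mathbb E|V|^p/\mathbb E|Z|^p=\mathbb E|V_1|^p/\gamma_p^p$, and Theorem 1 applies. ∎
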